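\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Confdim}{\operatorname{Confdim}}

\begin{document}

\title[A polygonal \.Zuk criterion and random groups]{A polygonal \.Zuk criterion and sharp Banach fixed point bounds for random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Banach version of \.Zuk's criterion for relations with any number of sides, and apply it to the Gromov density model with $k$ generators and relators of length $l$. At every density $d>\frac14$, a random group has asymptotically almost surely the fixed point property for any given uniformly curved space. For $\frac14<d<\frac12$ we also obtain property $(FL^p)$ for all $p\le c\,\frac{4d-1}{1-2d}\,l\log(2k-1)$, with $c>0$ universal. For $d\ge\frac13$ this range is optimal up to a universal factor. Together with work of Mackay and Frost, it determines the conformal dimension of the boundary up to a universal factor at every density below $\frac12$. Finally, at densities close to $\frac12$ we prove the fixed point property for any given Banach space of non-trivial type.
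\end{abstract}

\maketitle

\section{Introduction}

A group $\Gamma$ has property $(F_X)$, for a Banach space $X$, if all its affine isometric actions on $X$ have fixed points. It has property $(FL^p)$ if this holds for all $L^p$ spaces $X$. These notions were studied systematically in \cite{BFGM}. For finitely generated groups, $(FL^2)$ is Kazhdan's property (T). For a hyperbolic group, $(FL^p)$ fails once $p$ exceeds the conformal dimension of the boundary \cite{Bou}, so the range of $p$ for which it holds carries geometric information.

This paper concerns these properties for random groups in the density model. Oppenheim \cite{Opp21} proved a Banach \.Zuk criterion for partite complexes. He deduced that above density $\frac13$ random groups have $(F_X)$ for uniformly curved $X$, and $(FL^p)$ for $p$ up to a multiple of the relator length $l$. Recently \cite{Opp26} he showed that property (T) holds above density $\frac14$, which is the threshold by a theorem of Ashcroft \cite{Ash}. In the new range of densities, however, his Banach results are weaker: $p$ is only of order $\sqrt{l/\log l}$, and the uniformly curved space must satisfy a decay condition. Near density $\frac12$ there is a different gap: the known upper bound for $p/l$ tends to infinity, while the known lower bounds stay bounded.

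We close both gaps. We first prove a fixed point criterion for polygonal relations (Theorem \ref{criterion intro}). We then apply it, together with a second argument suited to densities near $\frac12$, to random groups (Theorems \ref{curved intro}, \ref{Lp intro} and \ref{type intro}). As a consequence we find the order of the conformal dimension at all densities (Theorem \ref{confdim intro}).

\subsection{A Banach \.Zuk criterion for polygons}

\.Zuk's criterion \cite{Zuk} deduces property (T) from expansion of the graph that records adjacent sides of triangular relations. For longer relations we use graphs that record adjacent \emph{arcs} of sides. Throughout the paper, finite sets carry the uniform probability measure and $\E$ denotes the corresponding average.

\begin{definition}\label{system def}
Let $n\ge3$. An \emph{$n$-gonal system} in a group $\Gamma$ consists of non-empty finite sets $W_i$, $i\in\Z/n$, with maps $W_i\to\Gamma$ that we omit from the notation, and a function $\omega:\prod_iW_i\to[0,\infty)$ such that
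$$\omega(s_1,\dots,s_n)>0\quad\Longrightarrow\quad s_1\cdots s_n=1\ \text{ in }\Gamma.$$
For $K\subseteq\Z/n$ put $W_K=\prod_{i\in K}W_i$, $s_K=(s_i)_{i\in K}$ and $\omega_K(x)=\E[\omega\mid s_K=x]$. For disjoint $I,J\subseteq\Z/n$ define $A_{I,J},M:L^2(W_J)\to L^2(W_I)$ by
$$A_{I,J}G(x)=\E_{y\in W_J}\,\omega_{I\cup J}(x,y)G(y),\qquad MG\equiv\E_{y\in W_J}G(y).$$
\end{definition}

An \emph{arc} is a set of consecutive elements of $\Z/n$. For $1\le j\le n/2$, a \emph{$j$-pair} is a pair $(I,J)$ of disjoint arcs with $|I|=\lceil\frac{j+1}2\rceil$ and $|J|=\lfloor\frac{j+1}2\rfloor$, such that $J$ immediately follows or immediately precedes $I$. For a Banach space $X$ set
$$\lambda_j^X=\max_{j\text{-pairs }(I,J)}\|(A_{I,J}-M)\otimes\id_X\|_{L^2(W_J;X)\to L^2(W_I;X)},\qquad \xi=\max_{i}\max_{x\in W_i}|\omega_{\{i\}}(x)-1|.$$

\begin{theorem}\label{criterion intro}
Let $\Gamma$ be a group with an $n$-gonal system, and let $X$ be a Banach space such that
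$$4\sum_{1\le j\le n/2}\lambda_j^X+6n\xi<1.$$
Then for every affine isometric action of $\Gamma$ on $X$ there is $v\in X$ such that $sv=s'v$ for all $s,s'\in W_0$.
\end{theorem}

No convexity or reflexivity of $X$ is assumed. When $n=3$ and $\xi=0$, the operators $A_{I,J}$ are the two halves of the random walks on bipartite links, and the hypothesis reads $\lambda_1^X<\frac14$. The corresponding bound in \cite{Opp21}, which treats more general actions on complexes, is $\frac1{13}$. For large $n$, the arcs involved cover only about a quarter of the polygon.

The idea that expansion between subwords of about a quarter of a relator, combined with harmonicity, suffices for property (T) is due to Oppenheim \cite{Opp26}. His proof uses four pieces, their first letters, and duality pairings controlled by uniform convexity. Our argument is linear. We fix one side of the polygon and reach every other side along the shorter way around. Harmonic cocycles are replaced by iterated averaging, a familiar device in proofs of fixed point theorems (see for instance \cite{LS}).

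\subsection{Fixed point properties in the Gromov model}

\begin{definition}[Gromov density model \cite{Gro,Oll}]
Fix $k\ge2$ and $0<d<1$. A group in $\D(k,l,d)$ is given by $k$ generators and a uniformly random set of $\lfloor(2k-1)^{dl}\rfloor$ cyclically reduced relators of length $l$. An event holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $l\to\infty$.
\end{definition}

For $d<\frac12$ the group is a.a.s.\ non-elementary hyperbolic, and for $d>\frac12$ it has a.a.s.\ at most two elements \cite{Gro,Oll}. In all our results $l$ runs through all integers.

After earlier work of Dru\c tu and Mackay \cite{DM}, it was shown in \cite{Opp21} that $(F_X)$ holds a.a.s.\ for every uniformly curved $X$ when $d>\frac13$ and $3\mid l$. For $d>\frac14$, it is proved in \cite{Opp26} for spaces whose curvature modulus (see Section \ref{spaces subsec}) decays faster than every power of $1/\log(1/t)$. We need neither restriction.

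\begin{theorem}[see Theorem \ref{curved thm} for a quantitative version]\label{curved intro}
Let $k\ge2$, $\frac14<d<\frac12$, and let $X$ be uniformly curved. Then $\Gamma\in\D(k,l,d)$ has property $(F_X)$ a.a.s.
\end{theorem}

For $L^p$ spaces, the best ranges known so far are
$$p\le C'(d-\tfrac13)\,l\log(2k-1)-C''\quad(d>\tfrac13,\ 3\mid l),\qquad p\le C_{k,d}\sqrt{l/\log l}\quad(d>\tfrac14),$$
from \cite{Opp21} and \cite{Opp26} respectively. Our main result is the following.

\begin{theorem}\label{Lp intro}
Let $k\ge2$ and $\frac14<d<\frac12$. Then a.a.s.\ $\Gamma\in\D(k,l,d)$ has property $(FL^p)$ for all
$$1\le p\le\frac1{25000}\cdot\frac{4d-1}{1-2d}\cdot l\log(2k-1).$$
\end{theorem}

By \cite{Bou} and \cite[Proposition 1.7]{Mac12}, property $(FL^p)$ fails a.a.s.\ for $p>\frac{16}{\log2}\cdot\frac{l\log(2k-1)}{1-2d}$. So the order in $l$ is optimal at every density in Theorem \ref{Lp intro}. For $d\ge\frac13$ the range is optimal in $k$, $l$ and $d$ together, up to a universal factor.

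The factor $\frac1{1-2d}$ does not come from better expansion. We read a relator as a trapezoid whose top is longer than its bottom by about $2(1-2d)l$. Expansion shows that the orbit of a point under the bottoms is slightly more concentrated than the orbit of a nearby point under the tops. We can chain about $\frac1{1-2d}$ such comparisons before the length doubles, and the gains multiply.

Our third result goes beyond uniformly curved spaces. Every super-reflexive space has non-trivial type, and so do some non-reflexive spaces \cite{Pis16}.

\begin{theorem}[see Theorem \ref{type thm} for a quantitative version]\label{type intro}
For every Banach space $X$ of non-trivial type there is $d(X)<\frac12$ such that, for $k\ge2$ and $d\ge d(X)$, a group $\Gamma\in\D(k,l,d)$ has property $(F_X)$ a.a.s.
\end{theorem}

We turn to the (Ahlfors regular) conformal dimension. Gromov and Pansu asked whether it detects the density; see \cite{Mac12}. Mackay \cite{Mac16} found its order for $d<\frac18$. For general $d$, the bounds of \cite{Mac12,Mac16,Opp21} and of Frost combine to give
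$$\frac{d}{C|\log d|}\le\frac{\Confdim(\partial_\infty\Gamma)}{l\log(2k-1)}\le\frac{Cd}{(1-2d)|\log d|}$$
(see \cite[Section 1]{Fro}). We show that the upper bound is the correct one.

\begin{theorem}\label{confdim intro}
There is a universal constant $C$ such that for all $k\ge2$ and $0<d<\frac12$, a group $\Gamma\in\D(k,l,d)$ satisfies a.a.s.
$$\frac1C\cdot\frac{d}{(1-2d)|\log d|}\le\frac{\Confdim(\partial_\infty\Gamma)}{l\log(2k-1)}\le C\cdot\frac{d}{(1-2d)|\log d|}.$$
\end{theorem}

\begin{remark}
The new part of Theorem \ref{confdim intro} is the lower bound as $d\to\frac12$. We do not know whether the factor $4d-1$ in Theorem \ref{Lp intro} has the right order as $d\to\frac14$, or whether $d(X)$ in Theorem \ref{type intro} can be chosen independently of $X$.
\end{remark}

\subsection{Organization}
Section \ref{prelim sec} contains background and a lemma on free groups. Theorem \ref{criterion intro} is proved in Section \ref{criterion sec}, and the results on random groups in Section \ref{random sec}.

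\section{Preliminaries}\label{prelim sec}

\subsection{Vector valued spaces and affine actions}

Banach spaces are real; a complex space is regarded as a real one. For a finite set $V$ and $G:V\to X$ we write $\|G\|_p=(\E\|G\|^p)^{1/p}$. A scalar matrix $T$ acts on $X$-valued functions as $T\otimes\id_X$. We denote the norm of this operator between the $L^2$ spaces by $\|T\|_X$, and the scalar $L^2$ norm by $\|T\|$.

Suppose that $AG(x)=\E_y\kappa(x,y)G(y)$, where $\kappa\ge0$ and all the averages $\E_y\kappa(x,y)$ and $\E_x\kappa(x,y)$ are at most $2$. The Cauchy--Schwarz inequality gives $\|AG(x)\|^2\le2\,\E_y\kappa(x,y)\|G(y)\|^2$. Hence, for every $X$,
\begin{equation}\label{regular bound}
\|A\|_X\le2\qquad\text{and}\qquad\|A-M\|_X\le3.
\end{equation}

An affine isometric action is written $v\mapsto gv$, and its linear part is denoted by $\pi$. Thus $gv-gw=\pi(g)(v-w)$, and $g$ commutes with convex combinations.

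\subsection{Uniformly curved spaces and type}\label{spaces subsec}

Call an operator $T$ between $L^2$ spaces of finite measure spaces \emph{fully contractive} if $\|T\|_Y\le1$ for all Banach spaces $Y$. The \emph{curvature modulus} of $X$ is
$$f_X(t)=\sup\{\|T\|_X: T\text{ is fully contractive and }\|T\|\le t\},$$
where the underlying sets are finite. The space $X$ is \emph{uniformly curved} \cite{Pis10} if $f_X(t)\to0$ as $t\to0$. One may equally restrict to operators from a space to itself, since an operator $L^2(V)\to L^2(U)$ is a corner of an operator on $L^2(U\sqcup V)$.

For $0<\theta\le1$ let $\mathcal E_\theta$ be the class of spaces with $f_X(t)\le t^\theta$ for $0<t\le1$. It grows as $\theta$ decreases, and it is closed under subspaces and quotients. By complex interpolation it contains all strictly $\theta$-Hilbertian spaces (\cite[Lemma 3.1]{Sal}; see also \cite[Section 2]{Opp21}). In particular, for $2\le p<\infty$, commutative and non-commutative $L^p$ spaces belong to $\mathcal E_{2/p}$.

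For $m\ge1$ let $\tau_m(X)\le1$ be the least constant such that
$$\E_{\sigma\in\{\pm1\}^m}\Big\|\frac1m\sum_{j=1}^m\sigma_jx_j\Big\|^2\le\tau_m(X)^2\,\frac1m\sum_{j=1}^m\|x_j\|^2\qquad\text{for all }x_1,\dots,x_m\in X.$$
The space $X$ has \emph{non-trivial type} if it has Rademacher type $r$ for some $1<r\le2$. In that case $\tau_m(X)=O(m^{1/r-1})$, so $\tau_m(X)\to0$.

\subsection{Words with prescribed ends}

Let $F$ be the free group on $k\ge2$ generators, let $a,b$ be two of the generators, and put $q=2k-1$. A \emph{letter} is a generator or the inverse of one. For a letter $\alpha$ and $t\ge3$, let $W_t(\alpha)$ be the set of reduced words of length $t$ that begin and end with $\alpha$. Then $W_t(\alpha)^{-1}=W_t(\alpha^{-1})$ and
\begin{equation}\label{word count}
q^{t-3}\le|W_t(\alpha)|\le q^{t-2}.
\end{equation}
Prescribing the ends of subwords in order to avoid cancellation is an idea of Kotowski and Kotowski \cite{KK}. The next lemma is a quantitative substitute for their finite index lemma.

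\begin{lemma}\label{words lemma}
Let $F$ act on $X$ by affine isometries, let $v\in X$ and $t\ge8$, and put $v^*=\frac12(av+a^2v)$. Then
$$\max_{|g|\le t}\|gv^*-v^*\|\le5\diam\{wv:w\in W_t(a)\}.$$
\end{lemma}

\begin{proof}
Let $D$ be the diameter on the right, and let $v'=av$. Let $z,z'$ be reduced words of the same length $j$, $1\le j\le t-3$, neither of which ends with $a^{-1}$. Choose a reduced word $u$ of length $t-j-1\ge2$ that begins with $a$ and such that $uz$ and $uz'$ are reduced. This is possible because at most three of the $2k$ letters are excluded from the last position of $u$. Then $uza,uz'a\in W_t(a)$, so
\begin{equation}\label{same length}
\|zv'-z'v'\|\le D.
\end{equation}

Let $\beta\in\{b,b^{-1}\}$. By \eqref{same length}, $\|\beta^2v'-v'\|=\|\beta v'-\beta^{-1}v'\|\le D$ and $\|a\beta v'-\beta^2v'\|\le D$. Therefore $\|\beta v'-a^{-1}v'\|=\|a\beta v'-v'\|\le2D$. If a reduced word $z$ ends with $a^{-1}$, we can replace its last letter by one of $b^{\pm1}$ and keep it reduced, and this moves $zv'$ by at most $2D$. It follows that $\|zv'-z'v'\|\le5D$ for all reduced words $z,z'$ of the same length $j\le t-3$. Equivalently, $\|gv'-v'\|\le5D$ whenever $|g|$ is even and at most $2t-6$.

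Now let $|g|\le t$, and note that $t+2\le2t-6$. We have
$$2(gv^*-v^*)=(gv'-v')+(gav'-av')=(gv'-av')+(gav'-v').$$
If $|g|$ is even, apply the previous bound to $g$ and $a^{-1}ga$. If $|g|$ is odd, apply it to $a^{-1}g$ and $ga$.
\end{proof}

\subsection{Bernstein's inequality}

We use the following case of the matrix Bernstein inequality \cite[Theorem 1.6]{Tro}, also for $1\times1$ matrices.

\begin{theorem}\label{Bernstein}
Let $(Z_r)$ be a finite family of independent real $d_1\times d_2$ random matrices with mean zero and $\|Z_r\|\le1$. Suppose that $\sum_r\E Z_rZ_r^{T}$ and $\sum_r\E Z_r^{T}Z_r$ have norm at most $S$. Then for $0<t\le S$,
$$\Prob\Big(\Big\|\sum_rZ_r\Big\|\ge t\Big)\le(d_1+d_2)\exp\Big(-\frac{3t^2}{8S}\Big).$$
\end{theorem}

\section{\.Zuk's criterion for polygons}\label{criterion sec}

Fix an $n$-gonal system in $\Gamma$ and an affine isometric action of $\Gamma$ on $X$. Expectations are taken over $s\in\prod_iW_i$, so the coordinates $s_i$ are independent. If $I,J$ are disjoint, $i\in I$, $u:W_I\to\Gamma$ and $G:W_J\to X$, then conditioning first on $s_I$ gives
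\begin{equation}\label{conditioning}
\E\big[\omega(s)\,\pi(u(s_I))G(s_J)\mid s_i\big]=\E\big[\pi(u(s_I))(A_{I,J}G)(s_I)\mid s_i\big].
\end{equation}

The following lemma controls the effect of any other side on a given side.

\begin{lemma}\label{side lemma}
Let $i\in\Z/n$ and $1\le j\le n-1$, and let $g:W_{i+j}\to X$ have mean zero. Define $H:W_i\to X$ by
$$H(s_i)=\E\big[\omega(s)\,\pi(s_i\cdots s_{i+j-1})\,g(s_{i+j})\mid s_i\big].$$
Then there is a constant $z\in X$ with $\|H-z\|_2\le\lambda^X_{\min(j,n-j)}\|g\|_2$.
\end{lemma}

\begin{proof}
Suppose first that $j\le n/2$. Let $h=\lceil\frac{j+1}2\rceil$, $I=\{i,\dots,i+h-1\}$ and $J=\{i+h,\dots,i+j\}$, so that $(I,J)$ is a $j$-pair. Put
$$u(s_I)=s_i\cdots s_{i+h-1},\qquad G(s_J)=\pi(s_{i+h}\cdots s_{i+j-1})\,g(s_{i+j}),$$
where an empty product is $1$. Then $\|G\|_2=\|g\|_2$, and averaging first over $s_{i+j}$ shows that $MG=0$. By \eqref{conditioning},
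$$H=\E\big[\pi(u)\,(A_{I,J}-M)G\mid s_i\big].$$
Conditional expectations are contractions and $\pi$ is isometric, so $\|H\|_2\le\lambda_j^X\|g\|_2$. We take $z=0$.

Suppose now that $j>n/2$, and let $j'=n-j$. On the support of $\omega$ every cyclic permutation of $s_1\cdots s_n$ is trivial in $\Gamma$, and hence
$$s_i\cdots s_{i+j-1}=s_{i-1}^{-1}\cdots s_{i-j'}^{-1}.$$
Let $h=\lceil\frac{j'+1}2\rceil$, $I=\{i-h+1,\dots,i\}$ and $J=\{i-j',\dots,i-h\}$, so that $(I,J)$ is a $j'$-pair. Put
$$u(s_I)=s_{i-1}^{-1}\cdots s_{i-h+1}^{-1},\qquad G(s_J)=\pi(s_{i-h}^{-1}\cdots s_{i-j'}^{-1})\,g(s_{i-j'}).$$
By \eqref{conditioning},
$$H=\E[\pi(u)MG\mid s_i]+\E\big[\pi(u)\,(A_{I,J}-M)G\mid s_i\big].$$
The first term is a constant, because $u$ does not involve $s_i$. The second has norm at most $\lambda_{j'}^X\|g\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion intro}]
Put $\gamma=4\sum_{j\le n/2}\lambda_j^X+6n\xi<1$. Choose any $v_0\in X$, and for $m\ge0$ define
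$$v_{m+1}=\E_{x\in W_{-m}}\,xv_m,\qquad g_m(x)=xv_m-v_{m+1}\ \ (x\in W_{-m}),\qquad V_m=\|g_m\|_2.$$
Each $g_m$ has mean zero.

Fix $m\ge n-1$. Let $i=-m \bmod n$ and $V^*=\max_{0\le j<n}V_{m-j}$. For every $s$,
$$\pi(s_i\cdots s_{i+j-1})\,g_{m-j}(s_{i+j})=s_i\cdots s_{i+j}\,v_{m-j}-s_i\cdots s_{i+j-1}\,v_{m-j+1}.$$
The sum over $j$ telescopes. So if $\omega(s)>0$, then
\begin{equation}\label{telescope}
\sum_{j=0}^{n-1}\pi(s_i\cdots s_{i+j-1})\,g_{m-j}(s_{i+j})=v_{m+1-n}-v_{m+1}=:z_m.
\end{equation}
Taking norms, multiplying by $\omega$ and averaging gives $(1-\xi)\|z_m\|\le(1+\xi)nV^*$. Since $\xi<\frac13$, we get
\begin{equation}\label{holonomy}
\|z_m\|\le2nV^*.
\end{equation}

Next, multiply \eqref{telescope} by $\omega$ and condition on $s_i$. Let $H_j$ be the function of Lemma \ref{side lemma} for $g=g_{m-j}$. We obtain $\omega_{\{i\}}\,(g_m-z_m)+\sum_{j=1}^{n-1}H_j=0$, that is,
$$g_m=z_m-\sum_{j=1}^{n-1}H_j+(1-\omega_{\{i\}})(g_m-z_m).$$
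By \eqref{holonomy} the last term has norm at most $3n\xi V^*$. By Lemma \ref{side lemma}, there is therefore a constant $z$ with $\|g_m-z\|_2\le\frac\gamma2V^*$. As $g_m$ has mean zero, also $\|z\|\le\frac\gamma2V^*$. Thus $V_m\le\gamma V^*$, and since $\gamma<1$ this implies
$$V_m\le\gamma\max_{1\le j<n}V_{m-j}.$$

It follows that $V_m$ decays exponentially. By \eqref{holonomy}, so does $\|v_{m+n}-v_m\|$, and therefore $v=\lim_{r\to\infty}v_{rn}$ exists. For $x,x'\in W_0$ we have
$$xv-x'v=\lim_{r\to\infty}\big(g_{rn}(x)-g_{rn}(x')\big)=0.\qedhere$$
\end{proof}

\section{Application to random groups in the Gromov density model}\label{random sec}

In this section $l$ is large. The terms $O(1)$ and $o(1)$ may depend on $k$, $d$ and the number of sides of the polygon. They never depend on the Banach space, the exponent $p$ or the action.

\subsection{Random polygons}

Let $\mathcal R$ be the set of relators of $\Gamma\in\D(k,l,d)$. Put $\rho=\frac14q^{-(1-d)l}$, and let $\mathcal R_0$ contain each cyclically reduced word of length $l$ independently with probability $\rho$. There are at most $\frac43q^l$ such words, so by Chebyshev's inequality $|\mathcal R_0|\le\lfloor q^{dl}\rfloor$ a.a.s. On this event we complete $\mathcal R_0$ uniformly at random to a set of size $\lfloor q^{dl}\rfloor$, and otherwise we sample such a set afresh. By symmetry the result is distributed as $\mathcal R$. We may therefore assume that $\mathcal R_0\subseteq\mathcal R$ a.a.s. Similarly, a group at density $d$ can be realized as a quotient of a group at any smaller density, and property $(F_X)$ passes to quotients.

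A \emph{pattern} is a sequence of sets $W_i=W_{t_i}(\alpha_i)$, $i\in\Z/n$, with $t_i\ge8$, $\sum_it_i=l$ and $\alpha_{i+1}\ne\alpha_i^{-1}$ for all $i$. Concatenation maps $\prod_iW_i$ injectively to cyclically reduced words of length $l$. Define
$$\omega(s)=\begin{cases}1/\rho&\text{if the word }s_1\cdots s_n\text{ lies in }\mathcal R_0,\\0&\text{otherwise.}\end{cases}$$
The values $\omega(s)$ are independent with mean $1$. When $\mathcal R_0\subseteq\mathcal R$, they form an $n$-gonal system in $\Gamma$.

For $K\subseteq\Z/n$ let $\Delta_K=\rho\prod_{i\notin K}|W_i|$. This is the expected number of words of $\mathcal R_0$ that fit the pattern and have a given value of $s_K$. By \eqref{word count},
\begin{equation}\label{Delta}
\log_q\Delta_K=dl-\sum_{i\in K}t_i+O(1).
\end{equation}

\begin{lemma}\label{concentration}
Fix $n$, and for each large $l$ choose a pattern with $n$ sides. A.a.s.\ the following hold for all $K\subseteq\Z/n$ and all disjoint non-empty $I,J\subseteq\Z/n$.
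\begin{enumerate}
\item If $\Delta_K\ge l^2$, then $|\omega_K-1|\le l\,\Delta_K^{-1/2}$ everywhere.
\item If $\Delta=\min(\Delta_I,\Delta_J)\ge l^2$, then $\|A_{I,J}-M\|\le l\,\Delta^{-1/2}$.
\item $\omega_K\le l^2\max(1,\Delta_K^{-1})$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $x\in W_K$, the variable $\Delta_K\omega_K(x)$ is binomial with mean $\Delta_K$. By Theorem \ref{Bernstein} with $S=\Delta_K$ and $t=l\sqrt S$, statement (1) fails at $x$ with probability at most $2e^{-3l^2/8}$. The same variable exceeds $t=l^2\max(\Delta_K,1)$ with probability at most $(e\Delta_K/t)^t\le2^{-l^2}$, which deals with (3) at $x$.

For (2), let $Z_s$ be the $W_I\times W_J$ matrix whose only non-zero entry is $\rho(\omega(s)-1)$, in position $(s_I,s_J)$. Let $Z=\sum_sZ_s$. Then $(A_{I,J}-M)G(x)=\Delta_I^{-1}\sum_yZ(x,y)G(y)$. Since $|W_J|/|W_I|=\Delta_I/\Delta_J$, passing to normalized measures gives
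$$\|A_{I,J}-M\|=\frac{\|Z\|}{\sqrt{\Delta_I\Delta_J}},$$
where $\|Z\|$ is the usual matrix norm. The sums $\sum_s\E Z_sZ_s^T$ and $\sum_s\E Z_s^TZ_s$ equal $(1-\rho)\Delta_I$ and $(1-\rho)\Delta_J$ times the identity. Apply Theorem \ref{Bernstein} with $S=\max(\Delta_I,\Delta_J)$ and $t=l\sqrt S$. It shows that (2) fails with probability at most $2q^le^{-3l^2/8}$.

A union bound over the $O(q^l)$ events finishes the proof.
\end{proof}

The \emph{balanced pattern} with $n$ sides has $\alpha_i=a$ and $t_i\in\{\lfloor l/n\rfloor,\lceil l/n\rceil\}$ for all $i$. For this pattern, Theorem \ref{criterion intro} produces a point $v$ such that $\{wv:w\in W_{t_0}(a)\}$ is a single point. By Lemma \ref{words lemma}, the point $v^*$ is then fixed by $\Gamma$. Thus, for the balanced pattern and on the event $\mathcal R_0\subseteq\mathcal R$,
\begin{equation}\label{balanced}
4\sum_{1\le j\le n/2}\lambda_j^X+6n\xi<1\quad\Longrightarrow\quad\Gamma\text{ has property }(F_X).
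\end{equation}

\subsection{Uniformly curved spaces}

\begin{theorem}\label{curved thm}
Let $k\ge2$, $\frac14<d<\frac12$ and $\Gamma\in\D(k,l,d)$.
\begin{enumerate}
\item Let $f:(0,1]\to(0,1]$ be a function with $f(t)\to0$ as $t\to0$. Then a.a.s.\ $\Gamma$ has $(F_X)$ for all $X$ with $f_X\le f$.
\item Let $\theta=\dfrac{14}{(d-\frac14)\,l\log q}$. Then a.a.s.\ $\Gamma$ has $(F_X)$ for all $X\in\mathcal E_\theta$.
\end{enumerate}
In particular, a.a.s.\ $\Gamma$ has the fixed point property for all commutative and non-commutative $L^p$ spaces with $2\le p\le\frac1{28}(4d-1)\,l\log q$.
\end{theorem}

\begin{proof}
Let $n=\lceil2/(d-\frac14)\rceil$. Since $d-\frac14<\frac14$, we have
\begin{equation}\label{n bounds}
2\le n(d-\tfrac14)\le\tfrac94.
\end{equation}
Use the balanced pattern with $n$ sides, and assume the conclusions of Lemma \ref{concentration}.

Let $(I,J)$ be a $j$-pair and put $r=\lfloor n/2\rfloor-j\ge0$. Each of $I,J$ has at most $\frac j2+1$ elements, and by \eqref{n bounds}
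$$d-\frac{j/2+1}n\ge\frac14+\frac1n-\frac j{2n}\ge\frac{r+2}{2n}.$$
By \eqref{Delta}, both $\Delta_I$ and $\Delta_J$ are at least $q^{(r+2)l/(2n)-O(1)}$. Hence $\omega_I$ and $\omega_J$ are uniformly $1+o(1)$. The case $j=1$ gives $\xi=o(1)$. Moreover,
$$\|A_{I,J}-M\|\le Cl\,q^{-(r+2)l/(4n)},$$
with $C$ independent of $l$. By \eqref{regular bound} the operator $\frac13(A_{I,J}-M)$ is fully contractive, so for every $X$
$$\lambda_j^X\le3f_X\big(Cl\,q^{-(r+2)l/(4n)}\big).$$

In case (1), the right side tends to $0$ uniformly in $X$, and \eqref{balanced} applies.

In case (2), we have $(Cl)^\theta=1+o(1)$, and \eqref{n bounds} gives $q^{-\theta l/(4n)}\le e^{-14/9}<0.22$. Therefore
$$4\sum_{j\le n/2}\lambda_j^X\le(12+o(1))\sum_{r\ge0}0.22^{\,r+2}\le\frac34+o(1),$$
and \eqref{balanced} applies again. The last statement is the condition $2/p\ge\theta$.
\end{proof}

Taking $f=f_X$ gives Theorem \ref{curved intro}.

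\begin{remark}
For $d>\frac13$ one may also take $n=3$. The same computation then gives $(FL^p)$ for $2\le p\le(d-\frac13)\,l\log q/\log13$. This contains the explicit range in \cite{Opp21}, whose denominator is $\log26$.
\end{remark}

\subsection{Spaces of non-trivial type}

Here we bound $\|A-M\|_X$ without using the spectrum. The idea is that a dense random graph realizes every sign pattern on $m$ vertices. A related use of type appears in Gurvits' bound on shattering by linear functionals \cite{Gur}.

\begin{lemma}\label{type lemma}
Let $U,V$ be finite sets, $m\ge1$, $B\ge1$ and $0<\delta\le1$. Let $\kappa:U\times V\to[0,B]$ and $AG(x)=\E_y\kappa(x,y)G(y)$. Assume that
\begin{enumerate}
\item $|\E_y\kappa(x,y)-1|\le\delta$ for all $x\in U$;
\item $\E_x\prod_{y\in S}\kappa(x,y)\le2$ for all $S\subseteq V$ with $|S|\le m$;
\item $m^2B^m\le\delta|V|$.
\end{enumerate}
Then $\|A-M\|_X\le3\tau_m(X)+C_m\sqrt\delta$ for every $X$, where $C_m$ depends only on $m$.
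\end{lemma}

\begin{proof}
In this proof implied constants depend only on $m$. Let $\Phi:U\to X^*$ and $G:V\to X$ satisfy $\|\Phi\|_2=\|G\|_2=1$. We must bound
$$\Lambda=\E_{x,y}(\kappa(x,y)-1)\langle\Phi(x),G(y)\rangle.$$
Take $x\in U$, $y_1,\dots,y_m\in V$ and $\sigma\in\{\pm1\}^m$ uniformly and independently. Put
$$P=\prod_{j:\,\sigma_j=1}\kappa(x,y_j),\qquad Y=\frac1m\sum_j\sigma_jG(y_j),\qquad\Lambda'=\E\big[P\,\langle\Phi(x),Y\rangle\big].$$
By symmetry, $\Lambda'=\E[P\sigma_1\langle\Phi(x),G(y_1)\rangle]$. Averaging over $(\sigma_j,y_j)$ for $j\ge2$ produces the factor
$$\Big(\frac{1+\E_y\kappa(x,y)}2\Big)^{m-1}=1+O(\delta).$$
Averaging over $\sigma_1$ produces the factor $\frac12(\kappa(x,y_1)-1)$. By (1), (2) and the Cauchy--Schwarz inequality, $\E_{x,y}(\kappa(x,y)+1)\|\Phi(x)\|\|G(y)\|\le3$. Hence $\Lambda'=\frac12\Lambda+O(\delta)$.

On the other hand,
$$|\Lambda'|^2\le\E\big[P\|\Phi(x)\|^2\big]\;\E\big[P\|Y\|^2\big].$$
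The first factor is $1+O(\delta)$ by (1). In the second, the tuples with distinct $y_j$ contribute at most $2\,\E\|Y\|^2\le2\tau_m(X)^2$ by (2). For the other tuples we use $P\le B^m$ and $\|Y\|^2\le\frac1m\sum_j\|G(y_j)\|^2$. Given any one $y_j$, a repetition has probability at most $m^2/|V|$, so by (3) these tuples contribute at most $\delta$. Altogether $|\Lambda|\le2\sqrt2\,\tau_m(X)+O(\sqrt\delta)$.
\end{proof}

\begin{theorem}\label{type thm}
Let $k\ge2$, $m\ge1$ and $\frac12-\frac1{24m}\le d<1$. Then a.a.s.\ $\Gamma\in\D(k,l,d)$ has $(F_X)$ for all Banach spaces $X$ with $\tau_m(X)\le\frac1{25}$.
\end{theorem}

\begin{proof}
Let $n=12m$. By passing to quotients we may assume that $d=\frac12-\frac1{2n}$. Use the balanced pattern with $n$ sides, and let $(I,J)$ be a $j$-pair. Since $|I|,|J|\le\frac n4+1$, both $\Delta_I$ and $\Delta_J$ are at least $q^{l/8-O(1)}$. So a.a.s.\ $\omega_I$ and $\omega_J$ are uniformly $1+o(1)$, and $\xi=o(1)$.

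If $j\le\frac n2-2$, then $\Delta_{I\cup J}\ge q^{l/(2n)-O(1)}$. By Lemma \ref{concentration}(1), the kernel $\omega_{I\cup J}-1$ of $A_{I,J}-M$ is uniformly $o(1)$. Hence $\lambda_j^X=o(1)$ uniformly in $X$.

Let $j\in\{\frac n2-1,\frac n2\}$. We apply Lemma \ref{type lemma} with $U=W_I$, $V=W_J$, $\kappa=\omega_{I\cup J}$ and $B=q^{2l/n}$. Here $\Delta_{I\cup J}\ge q^{-3l/(2n)-O(1)}$, so a.a.s.\ $\kappa\le B$ by Lemma \ref{concentration}(3). Also $|U|,|V|\ge q^{l/4-O(1)}$, while $B^m=q^{l/6}$. Thus conditions (1) and (3) hold with $\delta=o(1)$.

To check (2), fix $S$ with $|S|\le m$. The entries of $\kappa$ are independent with mean $1$. So the variables
$$\prod_{y\in S}\min(\kappa(x,y),B),\qquad x\in U,$$
are independent, lie in $[0,B^m]$, and have mean at most $1$ and variance at most $B^m$. Center them, divide by $B^m$, and apply Theorem \ref{Bernstein} with both parameters equal to $|U|/B^m$. Their average exceeds $2$ with probability at most $2\exp(-q^{l/12-O(1)})$. There are at most $(q^l+1)^m$ sets $S$, so (2) holds a.a.s.

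We conclude that a.a.s.\ $4\sum_j\lambda_j^X+6n\xi\le24\,\tau_m(X)+o(1)$ uniformly in $X$, and \eqref{balanced} applies.
\end{proof}

Theorem \ref{type intro} follows, since $\tau_m(X)\to0$ when $X$ has non-trivial type.

\subsection{$L^p$ spaces at densities close to $\frac12$}

When $p$ is much larger than $l$, interpolation no longer bounds the norm of $A-M$ on $L^p$ below $1$. We can still obtain a strict contraction by subtracting only a small multiple of $M$.

\begin{lemma}\label{scalar lemma}
Let $U,V$ be finite sets, and let $A:L^2(V)\to L^2(U)$ have a non-negative kernel. Let $0<\varepsilon\le\frac13$ and $p\ge\max(4,1/\varepsilon)$. Assume that
$$A1\le1+\varepsilon\qquad\text{and}\qquad\lambda:=\|A-M\|\le\frac\varepsilon2\,e^{-4\varepsilon p}.$$
Then for every function $G$ from $V$ to a closed subspace of an $L^p$ space,
$$\|(A-3\varepsilon M)G\|_p\le e^{-\varepsilon}\|G\|_p.$$
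\end{lemma}

\begin{proof}
By Fubini's theorem it suffices to treat real-valued $G$ with $\|G\|_p=1$. Then $\|G\|_2\le1$, and $\mu=\E G$ satisfies $|\mu|\le1$. Put $u=AG$ and $w=|u|/(1+3\varepsilon)$.

We first bound the large values of $w$. For $\tau\ge1$ let $Z=(|G|-\tau)_+$. Since $(x-1)_+\le x^p/p$ for $x\ge0$, we have $\E Z\le\tau^{1-p}/p\le\varepsilon\tau$. Therefore
$$|u|\le(1+\varepsilon)\tau+AZ\le(1+2\varepsilon)\tau+(A-M)Z.$$
By Chebyshev's inequality,
$$\Prob(w>\tau)\le\Prob\big((A-M)Z>\varepsilon\tau\big)\le\frac{\lambda^2}{\varepsilon^2\tau^2}\,\E\big[G^2\,\mathbf 1_{|G|>\tau}\big].$$
Integrating this bound, and using $\int_0^{|G|}p\tau^{p-3}d\tau=\frac p{p-2}|G|^{p-2}$, we get
$$\E[w^p\mathbf 1_{w>1}]=\Prob(w>1)+\int_1^\infty p\tau^{p-1}\Prob(w>\tau)\,d\tau\le\frac{\lambda^2}{\varepsilon^2}\Big(1+\frac p{p-2}\Big)\le\frac{3\lambda^2}{\varepsilon^2}.$$

The set $\Omega=\{|u-\mu|>\varepsilon\}$ has measure at most $\lambda^2/\varepsilon^2$. Outside $\Omega$ we have $|u-3\varepsilon\mu|\le\varepsilon+(1-3\varepsilon)|\mu|\le1-2\varepsilon$. On $\Omega$ we use $|u-3\varepsilon\mu|\le(1+6\varepsilon)\max(w,1)$. Hence
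$$\|u-3\varepsilon\mu\|_p^p\le e^{-2\varepsilon p}+e^{6\varepsilon p}\,\frac{4\lambda^2}{\varepsilon^2}\le2e^{-2\varepsilon p}\le e^{-\varepsilon p},$$
where the last step uses $\varepsilon p\ge1$.
\end{proof}

\begin{theorem}\label{ladder thm}
Let $k\ge2$ and $d=\frac12-\eta$ with $0<\eta\le\frac1{1000}$. Then a.a.s.\ $\Gamma\in\D(k,l,d)$ has $(F_X)$ for every closed subspace $X$ of an $L^p$ space, for all $p$ with
$$\frac3{100}\,l\log q\le p\le\frac{l\log q}{50000\,\eta}.$$
\end{theorem}

\begin{proof}
\emph{Step 1: the trapezoids.} Let
$$h=\Big\lfloor\frac1{50\eta}\Big\rfloor,\qquad t_i=\Big\lceil\frac l{10}\Big\rceil+i\lceil4\eta l\rceil\quad(0\le i\le h).$$
For large $l$ we have $t_h\le l/5\le2t_0$. For $0\le i<h$ put $L_i=l-t_i-t_{i+1}$. Write $L_i=c+c_1+c_2$ with integers $c=L_i/2+O(1)$ and $c_1,c_2=L_i/4+O(1)$. The $i$-th trapezoid is the pattern with five sides formed by the words $x\,y\,x'^{-1}y_2^{-1}y_1^{-1}$, where
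$$x\in W_{t_i}(a),\quad x'\in W_{t_{i+1}}(a),\quad y\in W_c(b),\quad y_1\in W_{c_1}(b),\quad y_2\in W_{c_2}(b).$$
We label its sides by these variables. On the support of its weight $\omega$, we have in $\Gamma$
\begin{equation}\label{trapezoid}
xy=y_1y_2\,x'.
\end{equation}

The sets of sides $\{x,y\}$ and $\{x,y_1,y_2\}$ each have total length
$$\frac l2-\frac{t_{i+1}-t_i}2+O(1)\le(d-\eta)l+O(1).$$
The sets $I=\{x,y_1\}$ and $J=\{y_2,x'\}$ each have total length at most
$$\frac l4+\frac{t_{i+1}}2+\frac{t_{i+1}-t_i}4+O(1)\le0.351\,l+O(1).$$
Since $d\ge0.499$, we get $\Delta_I,\Delta_J\ge q^{l/7}$ for large $l$. The number $h$ does not depend on $l$. So by \eqref{Delta} and Lemma \ref{concentration} there is $\delta=o(1)$ such that a.a.s., for all $h$ trapezoids,
\begin{equation}\label{trapezoid bounds}
|\omega_{\{x,y\}}-1|\le\delta,\quad|\omega_{\{x,y_1,y_2\}}-1|\le\delta,\quad|\omega_I-1|\le\delta,\quad\|A_{I,J}-M\|\le l\,q^{-l/14}.
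\end{equation}
Assume from now on that \eqref{trapezoid bounds} holds and that $\mathcal R_0\subseteq\mathcal R$.

Let $p$ lie in the stated range and put
$$\varepsilon=\frac{l\log q}{100\,p},\qquad\text{so that}\qquad500\,\eta\le\varepsilon\le\frac13\quad\text{and}\quad e^{-4\varepsilon p}=q^{-l/25}.$$
Once $l$ is large, independently of $p$, each operator $A_{I,J}$ satisfies the hypotheses of Lemma \ref{scalar lemma}.

\emph{Step 2: one comparison.} Fix an affine isometric action of $\Gamma$ on $X$. For $v\in X$ define
$$D(v)=\max_{|g|\le t_0}\|gv-v\|,\qquad r_i(v)=\inf_{z\in X}\big(\E_{x\in W_{t_i}(a)}\|xv-z\|^p\big)^{1/p},\qquad P_iv=\E_y\,yv,$$
where $y$ is the variable of the $i$-th trapezoid. Words of length at most $l$ move $v$ by at most $10D(v)$, and $r_i(v)\le2D(v)$. We claim that
\begin{equation}\label{rung}
r_i(P_iv)\le e^{-\varepsilon}\,r_{i+1}(v)+24\,\delta D(v).
\end{equation}

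Let $z\in X$ be such that $g(x')=x'v-z$ satisfies $\|g\|_p\le2D(v)$. The point $z=v$ qualifies, so it is enough to consider such $z$ in the infimum defining $r_{i+1}(v)$. Note that $\|z-v\|\le4D(v)$. Put $G(y_2,x')=\pi(y_2)g(x')$, so that $\|G\|_p=\|g\|_p$. By \eqref{trapezoid}, on the support of $\omega$,
$$xyv-v=(y_1y_2z-v)+\pi(y_1)G(y_2,x').$$
We multiply by $\omega$, condition on $x$, and examine the three terms.
\begin{itemize}
\item By the first bound in \eqref{trapezoid bounds}, the left side becomes $xP_iv-v$, up to an error of norm at most $10\delta D(v)$.
\item By the second bound, the first term on the right becomes the constant $\E[y_1y_2z-v]$, up to an error of norm at most $14\delta D(v)$.
\item By \eqref{conditioning}, the last term becomes
$$3\varepsilon\,\E_{y_1}\pi(y_1)MG+\E_{y_1}\pi(y_1)\big((A_{I,J}-3\varepsilon M)G\big)(x,y_1).$$
The first summand is a constant. By Lemma \ref{scalar lemma}, the second has $L^p$ norm at most $e^{-\varepsilon}\|g\|_p$ as a function of $x$.
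\end{itemize}
So the function $x\mapsto xP_iv$ lies within $e^{-\varepsilon}\|g\|_p+24\delta D(v)$ of a constant in the $L^p$ norm. This proves \eqref{rung}.

\emph{Step 3: chaining the comparisons.} Given $v$, let $v_h=v$ and $v_i=P_iv_{i+1}$ for $0\le i<h$. For every $w\in X$ we have $\|P_iw-w\|\le10D(w)$, and hence $D(P_iw)\le21D(w)$. Thus $D(v_i)\le21^hD(v)$ for all $i$. Applying \eqref{rung} $h$ times gives
$$r_0(v_0)\le\big(2e^{-h\varepsilon}+24h\,21^h\delta\big)D(v).$$
By \eqref{word count}, $|W_{t_0}(a)|^{1/p}\le q^{l/(10p)}=e^{10\varepsilon}$. Comparing the maximum with the $L^p$ norm, we get
$$\diam\{xv_0:x\in W_{t_0}(a)\}\le2e^{10\varepsilon}r_0(v_0).$$
Let $\Psi(v)=\frac12(av_0+a^2v_0)$. Lemma \ref{words lemma} now yields
$$D(\Psi(v))\le\big(20\,e^{-(h-10)\varepsilon}+o(1)\big)D(v).$$
Since $\eta\le\frac1{1000}$, we have $h-10\ge\frac1{50\eta}-11\ge\frac9{1000\eta}$. So $(h-10)\varepsilon\ge4.5$, and $20e^{-4.5}<\frac14$. For large $l$ it follows that
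$$D(\Psi(v))\le\tfrac12D(v)\qquad\text{for all }v\in X.$$
The bounds above also give $\|\Psi(v)-v\|\le C_hD(v)$, with $C_h$ depending only on $h$. Therefore the sequence $\Psi^m(v)$ is Cauchy. The function $D$ is continuous, so it vanishes at the limit, which is a fixed point of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lp intro}]
Theorem \ref{curved thm} covers $2\le p\le\frac1{28}(4d-1)\,l\log q$. In particular $\Gamma$ has property (T) a.a.s. Property (T) implies $(FL^p)$ for $1<p\le2$ by \cite{BFGM}, and for $p=1$ by \cite{BGM}.

If $1-2d\ge\frac1{500}$, then $25000(1-2d)\ge50$ and we are done. Otherwise $\eta=\frac12-d<\frac1{1000}$ and $\frac1{28}(4d-1)>\frac3{100}$. Theorem \ref{ladder thm} then covers the remaining values of $p$ up to $\frac{l\log q}{25000(1-2d)}$, and $4d-1<1$.
\end{proof}

\subsection{Conformal dimension}

We use two known results. The first is Bourdon's theorem \cite{Bou}: a non-elementary hyperbolic group $\Gamma$ acts properly by affine isometries on an $L^p$ space for every $p>\max(1,\Confdim(\partial_\infty\Gamma))$. The second combines the work of Mackay \cite{Mac12,Mac16} and Frost, and is stated as \cite[Theorem 1.1]{Fro}. There is a universal constant $C_0$ such that for $k\ge2$ and $0<d<\frac12$, a.a.s.
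\begin{equation}\label{Frost}
\frac{d(1-2d)^5}{C_0\,|\log(d(\frac12-d))|}\le\frac{\Confdim(\partial_\infty\Gamma)}{l\log q}\le\frac{C_0\,d}{(1-2d)|\log d|}.
\end{equation}
In \cite{Fro} the relators are sampled independently. For $d<\frac12$ they are a.a.s.\ distinct, so \eqref{Frost} holds in our model as well.

\begin{proof}[Proof of Theorem \ref{confdim intro}]
The upper bound is the one in \eqref{Frost}. If $d\le\frac13$, then $1-2d\ge\frac13$ and
$$|\log(d(\tfrac12-d))|\le|\log d|+\log6\le3|\log d|,$$
so the lower bound also follows from \eqref{Frost}. If $\frac13<d<\frac12$, then $4d-1>\frac13$ and $d<|\log d|$. By Theorem \ref{Lp intro} and Bourdon's theorem, a.a.s.
$$\frac{\Confdim(\partial_\infty\Gamma)}{l\log q}\ge\frac1{75000\,(1-2d)}\ge\frac1{75000}\cdot\frac d{(1-2d)|\log d|}.\qedhere$$
\end{proof}

\end{document}
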